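\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A Berry--Esseen bound with applications to spin glasses\\ on the Erd\H{o}s--R\'enyi random graph at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stein's method and a transport coupling bound the total variation distance to the normal, for a semiconvex function of sparse independent weights, by the asymmetry of its log moment generating function at one point. Neither locality nor decay of correlations is required. The bound is applied to the free energy of the Viana--Bray spin glass with Gaussian couplings, and of weighted Potts and $K$-SAT models. It gives a polynomial rate of normal approximation at every average degree and every positive temperature.
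\end{abstract}

\section{Introduction}

We prove a Berry--Esseen type theorem for statistics of a sparse random graph that need not be local in any sense, and apply it to spin glasses. In the basic example, $G_n$ is the Erd\H{o}s--R\'enyi graph with edge probability $c/(n-1)$, its edges carry independent standard normal couplings $J_{ij}$, and
\[
F_n=\log\sum_{s\in\{-1,1\}^n}\exp\Bigl(\beta\sum_{ij\in G_n}J_{ij}s_is_j+b\sum_i s_i\Bigr)
\]
is the free energy of the model of Viana and Bray (1985). With $Z$ standard normal, Theorem~\ref{thm:spin} shows that for \emph{every} $c>0$, $\beta>0$ and $b\in\mathbb R$ there are $C$ and $\delta>0$ such that
\[
\dTV\Bigl(\frac{F_n-EF_n}{\sqrt{\Var F_n}},\,Z\Bigr)\le Cn^{-\delta}.
\]
The same bound then holds in the Kolmogorov metric.

Stein's method handles counts of local configurations in $G_n$ very well. Barbour, Karo\'nski and Ruci\'nski (1989) gave smooth function bounds, and Goldstein (2013) obtained Kolmogorov bounds for degree counts by allowing the size bias coupling to be unbounded. One requirement survives in Goldstein's theorem, as in the general method of Chatterjee (2008): a certain conditional expectation must be shown to concentrate. For degree counts this is a direct calculation. For global statistics it is usually deduced from decay of correlations, as in Cao (2021), and in a spin glass at low temperature such decay is expected to fail.

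Here the concentration is obtained in a different way. If the Stein kernel of a semiconvex statistic were sometimes well above its mean, a small displacement of the underlying variables would raise the statistic more cheaply than its variance predicts. Its upper tail would then be heavier than its lower tail. So it is enough to compare the two tails at a single point, which may be taken far outside the central limit scale.

The setting is as follows. Let $0<p\le1/2$ and $M=Np$. For $e=1,\ldots,N$, let $u_e$ equal zero with probability $1-p$ and be standard exponential otherwise, and let $h_e$ be a mark with values in a standard Borel space. All these variables are independent. One may think of $e$ as a potential edge, present when $u_e>0$. We write $\partial_e=\partial/\partial u_e$, and $|\cdot|$ for the Euclidean norm.

\begin{theorem}\label{thm:main}
Let $Y=Y(u,h)$ be continuously differentiable in $u\in[0,\infty)^N$, with variance $\sigma^2>0$. Suppose that the following conditions hold.
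\begin{enumerate}
\item Setting $u_e$ to zero changes $Y$ by at most one, and $Y$ does not depend on $h_e$ when $u_e=0$.
\item $|\partial_eY|\le1$ for all $e$.
\item $Y(u',h)\ge Y(u,h)+\sum_e(u'_e-u_e)\,\partial_eY(u,h)-|u'-u|^2$ for all $u,u',h$.
\end{enumerate}
Put $W=(Y-EY)/\sigma$ and $\Lambda(\lambda)=\log Ee^{\lambda(Y-EY)}$. There is an absolute constant $C$ such that, whenever $\max\{p,M^{-1/2}\}\le\lambda\le1/16$,
\begin{equation}\label{eq:main}
\dTV(W,Z)\le\frac{C\sqrt\Delta}{\sigma},\qquad\text{where}\quad
\Delta=\frac{(\Lambda(\lambda)-\Lambda(-\lambda))_+}{\lambda^2}+M\lambda+\frac{\sqrt M}{\lambda}.
\end{equation}
\end{theorem}

Two simple cases show the role of the first term of $\Delta$. If $Y$ is a sum of independent terms, one for each $e$, that term is $O(M\lambda)$, and $W$ is asymptotically normal when $\sigma^2$ has order $M$. Now let the $h_e$ be independent signs and $Y=\log\cosh\sum_eh_e(1-e^{-u_e})$. Conditions 1--3 hold, but the limit is half normal. For $\lambda\gg M^{-1/2}$ we have that $\Lambda(\lambda)$ has order $M\lambda^2$ while $\Lambda(-\lambda)=O(\lambda\sqrt M)$, so (\ref{eq:main}) correctly gives nothing.

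The application is given in Section~\ref{sec:spin}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Sections~\ref{sec:upper} and~\ref{sec:lower} establish the estimate on $\Lambda$ that the application requires.

\section{Free energy on the Erd\H{o}s--R\'enyi random graph}\label{sec:spin}

Fix a finite set $S$, a probability measure $\nu$ on $S$ with full support, an integer $K\ge2$ and $\alpha>0$. Each $K$-subset $e$ of $\{1,\ldots,n\}$ is an edge independently with probability $p=\alpha n/\binom nK$. For $K=2$ this is $G_n$ with $c=2\alpha$. Each edge receives a weight $w_e=g(u_e)$, with $u_e$ standard exponential, and a copy $h_e$ of a random function $h:S^K\to\mathbb R$, all independently. With $s_e=(s_i)_{i\in e}$, the free energy is
\[
F_n=\log\int\exp\Bigl(\sum_ew_eh_e(s_e)\Bigr)\,\nu^{\otimes n}(ds).
\]
We call each term $w_eh_e$ a \emph{factor}, and assume the following.
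\begin{enumerate}
\item[(A)] The function $g:[0,\infty)\to[0,\infty)$ is $C^2$, with $g'$ and $g''$ bounded, $g(0)=0$ and $g\not\equiv0$.
\item[(B)] For some $\beta<\infty$ we have $|h|\le\beta$, and $h$ is not almost surely zero. The law of $h$ is invariant under permutations of its arguments.
\item[(C)] There are continuous functions $\kappa(w)$ and $\theta(w)<1$ on $[0,\infty)$ such that $U_w=1-e^{wh-\kappa(w)}$ satisfies $|U_w|\le\theta(w)$. Moreover, for all $w$ and $k\ge1$, the form
\[
\Xi_{k,w}(\rho_1,\ldots,\rho_K)=E\int\prod_{a=1}^kU_w(s_1^a,\ldots,s_K^a)\,\rho_1(ds_1)\cdots\rho_K(ds_K)
\]
is such that $\rho\mapsto\Xi_{k,w}(\rho,\ldots,\rho)$ is convex on the probability measures on $S^k$.
\end{enumerate}

Condition (A) allows exponential and uniform weights. It allows weights distributed as $|Z|$, for which $g'$ is the Mills ratio evaluated at $g$. It also allows weights that equal one on all but an arbitrarily small fixed fraction of the edges.

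Condition (C) is the usual hypothesis of the interpolation method; compare Panchenko and Talagrand (2004) and Abbe and Montanari (2015). It holds for every $\beta>0$ in the following models, in which $\epsilon,\epsilon_1,\ldots,\epsilon_K$ are independent symmetric signs. An external field is absorbed in $\nu$.
\begin{itemize}
\item \emph{Viana--Bray and diluted $K$-spin models, $K$ even.} Take $S=\{-1,1\}$, $h=\beta\epsilon s_1\cdots s_K$ and $\kappa=\log\cosh\beta w$. The function in (C) is zero for odd $k$, and is $\tanh^k(\beta w)(\int s^1\cdots s^k\,d\rho)^K$ for even $k$.
\item \emph{Potts antiferromagnet.} Take $K=2$, $h=-\beta\mathbf 1(s_1=s_2)$ and $\kappa=0$. The function is $(1-e^{-\beta w})^k\sum_s\rho(s)^2$.
\item \emph{$K$-SAT.} Take $S=\{-1,1\}$, $h=-\beta\prod_j\mathbf 1(s_j=\epsilon_j)$ and $\kappa=0$. The function is the $K$th power of a nonnegative linear function of $\rho$.
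\end{itemize}

\begin{theorem}\label{thm:spin}
Assume (A)--(C). For every $\alpha>0$ there exist $C<\infty$ and $\delta>0$ such that, for all sufficiently large $n$, the variance $\sigma_n^2$ of $F_n$ lies in $[n/C,Cn]$ and
\[
\dTV\bigl((F_n-EF_n)/\sigma_n,\,Z\bigr)\le Cn^{-\delta}.
\]
\end{theorem}

Earlier limit theorems for such quantities rely on a replica symmetric description of the model. Guerra and Toninelli (2004) studied fluctuations of the Viana--Bray model in its high temperature region. Chatterjee et al.\ (2024) proved that the number of solutions of random 2-SAT is asymptotically lognormal, and Coja-Oghlan et al.\ (2026) treated the Ising ferromagnet. For optimization problems see Cao (2021) and Glasgow, Kwan, Sah and Sawhney (2024). On the complete graph, Chen, Dey and Panchenko (2017) combined Stein's method with disorder chaos to obtain a central limit theorem at all temperatures in a nonzero field. We know of no published normal approximation for a diluted spin glass that covers the low temperature phase.

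Theorem~\ref{thm:spin} has limits. The exponent $\delta$ is small and depends on the model, and we do not reach the rate $n^{-1/2}$. Constant weights and zero temperature are not covered.

To check the hypothesis on $\Lambda$ we use the Poisson version of the model. It has a Poisson$(\alpha n)$ number of factors, whose $K$ arguments are spins at independent uniform vertices. Let $F'_n$ be its free energy and $\varphi_n(\lambda)=\lambda^{-1}\log Ee^{\lambda F'_n}$. Except in Section~\ref{sec:main}, the letters $C$ and $c$ denote positive constants that depend only on the model and may change from line to line.

\begin{proposition}\label{prop:mgf}
There exist $\lambda_0>0$, $\delta_0\in(0,1/2]$ and numbers $b_n$ with $|b_n|\le Cn$ such that
\[
\varphi_n(\lambda)\le EF'_n+\lambda b_n+C(n\lambda^2+n^{1-\delta_0})\qquad\text{for }0<|\lambda|\le\lambda_0.
\]
\end{proposition}

The important feature is that the same $b_n$ serves for both signs of $\lambda$.

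\begin{proof}[Proof of Theorem~\ref{thm:spin}]
The Efron--Stein inequality gives $\sigma_n^2\le Cn$. Given the hypergraph, each isolated edge contributes to $F_n$ an independent copy of $\log\int e^{g(u)h}d\nu^{\otimes K}$. This variable is continuous in $u$ and vanishes at $u=0$. If it were degenerate, then $\int e^{wh}d\nu^{\otimes K}=1$ on an interval of $w$, forcing $h=0$ almost surely. The expected number of isolated edges is at least $cn$, so $\sigma_n^2\ge cn$.

Next we truncate. Let $\chi$ be a $C^2$ function with $0\le\chi'\le1$ and $|\chi''|\le1$, equal to $u$ for $u\le6\log n$ and constant for $u\ge6\log n+2$. Let $\tilde F$ be the free energy with weights $g(\chi(u_e))$. Both $P(\tilde F\ne F_n)$ and $E(\tilde F-F_n)^2$ are $O(n^{-5})$, so it suffices to prove the bound for $\tilde F$.

Set $u_e=0$ for absent edges. The free energy is convex in the weights, with partial derivatives bounded by $\beta$. By (A), it follows that $Y=\tilde F/B$ satisfies Conditions 1--3 with $B=C\log n$ and $M=\alpha n$.

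In the Poisson model the number of factors on a given $K$-set is Poisson with mean $p(1+O(1/n))$. The number of factors with a repeated vertex is Poisson with bounded mean. Since $p=O(1/n)$, coupling the two models independently on each $K$-set gives $|\tilde F-F'_n|\le R$ with $Ee^{cR}\le C$. For small $t>0$, H\"older's inequality with exponent $q=(1-t/c)^{-1}$ yields
\[
\frac1t\log Ee^{t\tilde F}\le\varphi_n(qt)+C\qquad\text{and}\qquad-\frac1t\log Ee^{-t\tilde F}\le\varphi_n(-t/q)+C .
\]
Add these inequalities with $t=\lambda/B$ and apply Proposition~\ref{prop:mgf}. As $q-1/q=O(t)$ and $|E\tilde F-EF'_n|\le C$, we obtain
\[
\Lambda(\lambda)-\Lambda(-\lambda)\le C(n\lambda^3+\lambda n^{1-\delta_0}).
\]
With $\lambda=n^{-\delta_0/2}$ we have $\Delta\le Cn^{1-\delta_0/2}$, and Theorem~\ref{thm:main} gives the bound $Cn^{-\delta_0/4}\log n$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

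Constants in this section are absolute. Write $u_e=(-\log x_e)_+$ with $x_e$ uniform on $(0,1/p)$, and let $\xi_e=(x_e,h_e)$. Call $(\psi_e)$ a \emph{control} if each $\psi_e$ is a bounded function of $\xi_1,\ldots,\xi_e$ with conditional mean zero given $\xi_1,\ldots,\xi_{e-1}$. Displaying only the dependence on $x_e$, put
\[
\bar\psi_e(x)=\frac{\mathbf 1(x<1)}x\int_0^x\psi_e(y)\,dy .
\]

\begin{lemma}\label{lem:control}
For every control and every $C^1$ function $f$,
\begin{equation}\label{eq:ibp}
E[\psi_ef(Y)]=E[\bar\psi_ef'(Y)\,\partial_eY].
\end{equation}
Suppose also that $|\psi_e|\le C\lambda$, and that a random vector $u'$ satisfies $|u'_e-u_e|\le C\lambda$ and
\begin{equation}\label{eq:displace}
u'_e=0\ \text{ if }x_e\ge1+C\lambda,\qquad|u'_e-u_e-\bar\psi_e|\le C\lambda^2\ \text{ if }x_e\le1-C\lambda .
\end{equation}
Then $Y(u',h)\ge Y+\sum_e\bar\psi_e\,\partial_eY-R$, where $R\ge0$ and $ER\le CM\lambda^2$.
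\end{lemma}

\begin{proof}
Fix all variables other than $\xi_e$. By Condition 1 we may subtract from $f(Y)$ its value at $u_e=0$. The difference is the integral of $f'(Y)\partial_eY$ over $[0,u_e]$, and Fubini's theorem gives (\ref{eq:ibp}).

For the second claim, Conditions 2 and 3 allow $R=\sum_e|u'_e-u_e-\bar\psi_e|+|u'-u|^2$. Now use $P(x_e\le1+C\lambda)\le Cp$ and $P(|x_e-1|\le C\lambda)\le Cp\lambda$.
\end{proof}

Let $d_e=E[Y\mid\xi_1,\ldots,\xi_e]-E[Y\mid\xi_1,\ldots,\xi_{e-1}]$. By Condition 1 we have $|d_e|\le2$, and $|d_e|\le p$ when $x_e\ge1$. Hence $\sigma^2=\sum_eEd_e^2\le CM$. By (\ref{eq:ibp}), the variable $\tau=\sum_e\bar d_e\,\partial_eY$ is a Stein kernel:
\[
E[(Y-EY)f(Y)]=E[\tau f'(Y)],\qquad E\tau=\sigma^2 .
\]
For a continuous test function with values in $[0,1]$, the solution of the Stein equation satisfies $|f'|\le2$ [Chen, Goldstein and Shao (2011), Lemma 2.4]. Therefore
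\begin{equation}\label{eq:stein}
\dTV(W,Z)\le2\sigma^{-2}E|\tau-\sigma^2| .
\end{equation}

The next lemma is an approximate analogue of an inequality of Chen (2023) for convex functions of a Gaussian vector; see also Paouris and Valettas (2018).

\begin{lemma}\label{lem:lowertail}
$\Lambda(-\lambda)\le\lambda^2\sigma^2/2+CM\lambda^3$.
\end{lemma}

\begin{proof}
Let $P'$ have density proportional to $e^{-\lambda Y}$. Under $P'$, the conditional density $r_e$ of $\xi_e$ given its predecessors, relative to its original law, lies in $[e^{-2\lambda},e^{2\lambda}]$.

We construct $u'$ one coordinate at a time, keeping the marks. Evaluate $r_e$ at the coordinates already constructed. If $x_e<\int_0^1r_e(y)\,dy$, solve $\int_0^{x'_e}r_e(y)\,dy=x_e$ and put $u'_e=-\log x'_e$. Otherwise put $u'_e=0$. Then $Y(u',h)$ has the law of $Y$ under $P'$, and $\psi_e=r_e-1$ is a control with $|\psi_e|\le C\lambda$. When $x_e\le1-C\lambda$ we have
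\[
e^{u'_e-u_e}=x_e/x'_e=1+\bar\psi_e(x'_e)=1+\bar\psi_e(x_e)+O(\lambda^2),
\]
and the other requirements of Lemma~\ref{lem:control} are clear. That lemma gives
\[
EY(u',h)\ge EY+\sum_eE[\psi_ed_e]-CM\lambda^2 .
\]
The relative entropy of $P'$ is $\mathrm{KL}=\sum_eE[r_e\log r_e]\ge\frac12e^{-2\lambda}\sum_eE\psi_e^2$. Since $\Lambda(-\lambda)=-\lambda(EY(u',h)-EY)-\mathrm{KL}$,
\[
\Lambda(-\lambda)\le\sum_eE\bigl[-\lambda\psi_ed_e-\tfrac12e^{-2\lambda}\psi_e^2\bigr]+CM\lambda^3\le\tfrac12e^{2\lambda}\lambda^2\sigma^2+CM\lambda^3 .
\]
The claim follows from $\sigma^2\le CM$.
\end{proof}

We now displace the variables in the direction that increases $Y$. Eldan and Lee (2018) use a perturbed drift together with semiconvexity in a similar way, to prove anticoncentration.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\tilde d_e=d_e$ for $x_e<1$, and $\tilde d_e=-\frac p{1-p}\int_0^1d_e(y)\,dy$ for $x_e\ge1$. Then $\tilde d_e$ integrates to zero over $(0,1/p)$ for each value of the mark. Also $|\tilde d_e|\le2$, and $|\tilde d_e|\le4p$ for $x_e\ge1$. Since $p\le\lambda$, the sum $Q=\sum_e\tilde d_e^{\,2}$ satisfies $EQ=\sigma^2+O(M\lambda)$.

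Fix $a\in[1,2]$, let $t=a\lambda$, and set
\[
x'_e=x_e-t\int_0^{x_e}\tilde d_e(y)\,dy,\qquad u'_e=(-\log x'_e)_+ .
\]
For fixed marks, $x\mapsto x'$ is a triangular bijection of $(0,1/p)^N$. Changing variables one coordinate at a time,
\[
E\Bigl[e^{\lambda Y(u',h)}\prod_e(1-t\tilde d_e)\Bigr]=Ee^{\lambda Y}.
\]
We always have $x'_e/x_e=1+O(\lambda)$, and $x'_e=x_e(1-t\bar d_e)$ when $x_e<1$. So Lemma~\ref{lem:control} applies with $\psi_e=td_e$, and $Y(u',h)\ge Y+t\tau-R$. Using $\log(1-y)\ge-y-y^2/2-|y|^3$ for $|y|\le1/2$, we find that $Ee^{D}\le1$, where
\[
D=\lambda^2\Bigl(a\tau-\frac{a^2}2Q\Bigr)-\Lambda(\lambda)+\lambda(Y-EY)-t\sum_e\tilde d_e-\lambda R-t^3\sum_e|\tilde d_e|^3 .
\]
In particular $ED_+\le1$. The variables $Y-EY$ and $\sum_e\tilde d_e$ have second moments at most $CM$, and the last two terms have expectation $O(M\lambda^3)$. By Lemma~\ref{lem:lowertail}, $\Lambda(\lambda)/\lambda^2\le\sigma^2/2+C\Delta$. As $\lambda^{-2}\le\sqrt M/\lambda$, the variable $X_a=a\tau-a^2Q/2-\sigma^2/2$ therefore satisfies
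\[
E(X_a)_+\le C\Delta,\qquad EX_a=-(a-1)^2\sigma^2/2+O(M\lambda).
\]
Hence $E|X_a|\le C\Delta+(a-1)^2\sigma^2$. Now $X_1-a^{-2}X_a$ equals $(1-1/a)\tau$ plus a constant, so
\[
(a-1)E|\tau-\sigma^2|\le C\bigl(\Delta+(a-1)^2\sigma^2\bigr).
\]
We may assume that $\Delta\le\sigma^2$. Take $a=1+\sqrt\Delta/\sigma$ and apply (\ref{eq:stein}).
\end{proof}

\section{Proof of Proposition \ref{prop:mgf}: the upper bound}\label{sec:upper}

We bound $\varphi_n(\lambda)$ from above by a functional of M\'ezard--Parisi type that is smooth in $\lambda$. The interpolation is that of Franz and Leone (2003) and Panchenko and Talagrand (2004). It is applied here to moments of the partition function, as Talagrand (2007) did on the complete graph. Section~\ref{sec:lower} shows that at $\lambda=0$ the bound is accurate to within $n^{1-\delta_0}$.

A \emph{system} consists of random elements $\zeta_0,\ldots,\zeta_L$ of standard Borel spaces, called levels, and a function $H$ of them that is bounded given $\zeta_0$. Let $\cF_\ell$ be generated by $\zeta_0,\ldots,\zeta_\ell$. Given exponents $-1/2\le m_0<\cdots<m_L=1$, set
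\begin{equation}\label{eq:rec}
H_L=H,\qquad H_{\ell-1}=\frac1{m_\ell}\log E\bigl[e^{m_\ell H_\ell}\mid\cF_{\ell-1}\bigr],
\end{equation}
and call $m_0^{-1}\log Ee^{m_0H_0}$ the \emph{value} of the system. Expressions with a zero exponent are defined by continuity. Values add over independent systems. If the factors are placed at level $0$, the spins at level $L$, and $m_0=\lambda$, then the value of the Poisson model is $\varphi_n(\lambda)$.

The \emph{tilted law} is obtained by multiplying the conditional law of level $\ell$ by $e^{m_\ell(H_\ell-H_{\ell-1})}$. We write $\av\cdot_\ell$ and $\Var_\ell$ for tilted expectation and variance given $\cF_\ell$. If $V$ is added to $H$, the change $V_\ell=(H+V)_\ell-H_\ell$ obeys (\ref{eq:rec}) under the tilted law of $H$.

A \emph{shape} is a rooted plane tree in which every internal node has at least two children. There are at most $16^k$ shapes with $k$ leaves. Let $\cT_\ell$ be the set of shapes whose internal nodes $v$ carry times $t_v\in\{\ell,\ldots,L-1\}$, strictly increasing away from the root. Leaves have time $L$, and a single leaf is allowed. For $T\in\cT_\ell$ let $|T|$ be the number of leaves and, with $r_v$ the number of children of $v$, let
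\[
\omega(T)=\prod_{v\text{ internal}}\omega_{t_v,r_v},\qquad\omega_{t,r}=\frac1{r!}\prod_{a=1}^{r-1}(am_{t+1}-m_t).
\]

A tree $T\in\cT_\ell$ describes $|T|$ \emph{replicas} of the system. They share all levels up to the time of the root. There they split into conditionally independent continuations, one for each subtree, and so on. We also write $\av\cdot_\ell$ for the average over replicas drawn in this way from the tilted law.

\begin{lemma}\label{lem:tree}
Let $|U|\le\theta<1$ and $V=\log(1-U)$. There is $\lambda_0>0$, depending only on $\theta$, such that if $m_0\ge-\lambda_0$ then
\begin{equation}\label{eq:tree}
\frac{1-e^{m_\ell V_\ell}}{m_\ell}=\sum_{T\in\cT_\ell}\omega(T)\Bigl\langle\prod_{a=1}^{|T|}U^a\Bigr\rangle_\ell,
\end{equation}
where $U^a$ is $U$ evaluated in replica $a$. If $m_0\ge0$ all weights are nonnegative, and if $m_0=0$ those with $T\in\cT_0$ and $|T|=k$ sum to $1/k$. If $m_0<0$, then $\sum_{\omega(T)<0}|\omega(T)|\theta^{|T|}\le C_\theta m_0^2$.
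\end{lemma}

\begin{proof}
Let $U_\ell$ be the left side of (\ref{eq:tree}). Then $U_L=U$ and $U_t=f_t(\av{U_{t+1}}_t)$, where
\[
f_t(x)=\frac{1-(1-m_{t+1}x)^{m_t/m_{t+1}}}{m_t}=x+\sum_{r\ge2}\omega_{t,r}x^r .
\]
Iteration gives (\ref{eq:tree}), once we bound $A_t=\sum_{\cT_t}|\omega(T)|\theta^{|T|}$. If $m_{t+1}\ge0$, the weights in $\cT_t$ are nonnegative, and taking $U\equiv\theta$ gives $A_t=(1-(1-\theta)^{m_t})/m_t\le1/(1-\theta)$. This proves all claims when $m_0\ge0$.

Let $m_0=-\lambda<0$, and let $t_*$ be the last index with $m_{t_*}<0$. For $t<t_*$ and $\eta_t=m_{t+1}-m_t$, we have $\omega_{t,2}=\eta_t/2$ and $|\omega_{t,r}|\le\eta_t\lambda^{r-2}/2$. Let $B_t$ be the part of $A_t$ from trees in which all nodes with time less than $t_*$ have two children. These trees have nonnegative weight. We have $A_{t_*}=B_{t_*}$ and
\[
B_t=B_{t+1}+\frac{\eta_t}2B_{t+1}^2,\qquad A_t\le A_{t+1}+\frac{\eta_tA_{t+1}^2}{2(1-\lambda A_{t+1})} .
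\]
Since $\sum_{t<t_*}\eta_t\le\lambda$, for small $\lambda$ the $A_t$ stay bounded and $A_0-B_0\le C_\theta\lambda^2$.
\end{proof}

Starting from exponents with $m_0=0$, we will move all of them at once, setting
\begin{equation}\label{eq:shift}
m_\ell(\lambda)=m_\ell+\lambda(1-m_\ell),\qquad|\lambda|\le1/2 .
\end{equation}

\begin{lemma}\label{lem:smooth}
Suppose that $|H|\le A$ given $\zeta_0$, with $A\ge1$. Under (\ref{eq:shift}), the first two derivatives of $H_0$ in $\lambda$ are bounded by $CA^4$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Put $X_\ell=H_\ell-H_{\ell-1}$, and write $m$ for $m_\ell(\lambda)$. The quantity $m\av{X_\ell}_{\ell-1}$ is a relative entropy, and so is nonnegative. Under the tilted law, $H_\ell$ is thus a bounded supermartingale while the exponents are nonpositive, and a bounded submartingale afterwards. Consequently, for every $j$,
\begin{equation}\label{eq:energy}
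\sum_{\ell>j}\av{X_\ell^2}_j\le CA^2,\qquad\sum_{\ell>j}\bigl\langle|\av{X_\ell}_{\ell-1}|\bigr\rangle_j\le CA .
\end{equation}

Let $\Phi_\ell'$ and $\Phi_\ell''$ be the partial derivatives in $m$ of the right side of (\ref{eq:rec}). Then
\[
\Phi_\ell'=\av{X_\ell}_{\ell-1}/m\ge0,\qquad\Phi_\ell''=(\Var_{\ell-1}X_\ell-2\Phi'_\ell)/m .
\]
We use these formulas when $|m|\ge1/A$. When $|m|<1/A$, write the right side of (\ref{eq:rec}) as the integral over $v\in[0,1]$ of the mean of $H_\ell$ under the tilt $vm$. These tilts have mutually bounded densities, so $\Phi'_\ell\le C\av{X_\ell^2}_{\ell-1}$ and $|\Phi''_\ell|\le CA\av{X_\ell^2}_{\ell-1}$. By (\ref{eq:energy}), $\sum_{\ell>j}\av{\Phi'_\ell}_j\le CA^2$ and $\sum_{\ell>j}\av{|\Phi''_\ell|}_j\le CA^3$.

With dots for derivatives in $\lambda$, so that $0\le\dot m\le1$, we have
\begin{align*}
\dot H_{\ell-1}&=\av{\dot H_\ell}_{\ell-1}+\dot m\Phi'_\ell,\\
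\ddot H_{\ell-1}&=\av{\ddot H_\ell}_{\ell-1}+m\Var_{\ell-1}\dot H_\ell+2\dot m\operatorname{Cov}_{\ell-1}(X_\ell,\dot H_\ell)+\dot m^2\Phi''_\ell .
\end{align*}
By the first identity, $\dot H_\ell$ is a supermartingale with values in $[0,CA^2]$. Its conditional variances therefore have expected sum at most $CA^4$. Summing the second identity and using the Cauchy--Schwarz inequality completes the proof.
\end{proof}

Since the weights are unbounded, we interpolate only on part of the graph. Fix $u_*>0$ with $K(K-1)\alpha e^{-u_*}\le1/3$. Call a factor \emph{strong} if $u>u_*$ and \emph{weak} otherwise, and let $\alpha'=\alpha(1-e^{-u_*})$. Weak factors are bounded by a constant and satisfy $|U_w|\le\theta$ for a fixed $\theta<1$.

The strong factors divide the vertices into components $\Gamma$, where isolated vertices count as components. Compare the component of a given vertex with a branching process of mean at most $1/3$. Its number of vertices $|\Gamma|$ has mean at most $3/2$, and its size, number of factors and total weight have exponential tails, uniformly in $n$.

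A \emph{trial} $\pi$ consists of exponents $0=m_0<\cdots<m_L=1$, a sequence of levels, and an $S$-valued function of these levels, the trial spin. For a component $\Gamma$, let $H^\Gamma$ be the sum of its strong factors and of Poisson$(K\alpha')$ weak factors at each of its vertices. Each of these weak factors takes the spin of that vertex as one argument, and independent copies of the trial spin as the other $K-1$. Let $H^\circ$ be a single weak factor evaluated at $K$ independent copies. Define
\[
\Psi_\pi(\Gamma)=E[H^\Gamma_0\mid\Gamma]-(K-1)\alpha'|\Gamma|\,EH^\circ_0,\qquad P_n(\pi)=E\sum_\Gamma\Psi_\pi(\Gamma).
\]

\begin{lemma}\label{lem:upper}
There are $C$ and $\lambda_0>0$ such that, for every $n$ and every trial $\pi$, there is $b$ with $|b|\le Cn$ and
\[
\varphi_n(\lambda)\le P_n(\pi)+\lambda b+Cn\lambda^2\qquad\text{for }0<|\lambda|\le\lambda_0 .
\]
\end{lemma}

\begin{proof}
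Use the exponents (\ref{eq:shift}). For $v\in[0,1]$, let $I(v)$ be the value of the system on $n$ spins with all the strong factors and three independent Poisson families of weak factors. The families have means
\[
v\alpha'n,\qquad(1-v)K\alpha'n,\qquad v(K-1)\alpha'n .
\]
In them, respectively $K$, one and none of the arguments are spins at uniform vertices. The remaining arguments are independent copies of the trial spin.

The derivative of the value in the mean of one family is the average of $(e^{\lambda V_0}-1)/\lambda$. Here $V=\kappa(w)+\log(1-U_w)$ is one additional factor from that family, and level $0$ of the existing system is tilted by $e^{\lambda H_0}$. For $T$ with $k$ leaves, let
\[
R_T=\frac1n\sum_{i=1}^n\delta_{(s_i^1,\ldots,s_i^k)}
\]
be the empirical distribution of the replicas, and let $\pi_T$ be the law on $S^k$ of the replicas of the trial spin. Apply Lemma~\ref{lem:tree}. The terms $(e^{\lambda\kappa(w)}-1)/\lambda$ cancel between the three families, and $I'(v)$ is the average of
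\[
-\alpha'n\,e^{\lambda\kappa(w)}\sum_{T\in\cT_0}\omega(T)\bigl[\Xi(R_T,\ldots,R_T)-K\Xi(R_T,\pi_T,\ldots,\pi_T)+(K-1)\Xi(\pi_T,\ldots,\pi_T)\bigr],
\]
where $\Xi=\Xi_{|T|,w}$. The form $\Xi$ is symmetric by (B), so by (C) the bracket lies in $[0,2K\theta^{|T|}]$. Only negative weights can make a positive contribution, and Lemma~\ref{lem:tree} gives $I'(v)\le Cn\lambda^2$. Integrating over $v$,
\begin{equation}\label{eq:interp}
\varphi_n(\lambda)\le\frac1\lambda\log E\exp\Bigl(\lambda\sum_\Gamma H_0^\Gamma(\lambda)\Bigr)-(K-1)\alpha'n\,E\frac{e^{\lambda H_0^\circ(\lambda)}-1}\lambda+Cn\lambda^2 .
\end{equation}
By Lemma~\ref{lem:smooth}, the last expectation equals $EH^\circ_0(0)+\lambda b'+O(\lambda^2)$ with $|b'|\le C$.

To expand the first term, reveal the components one at a time. When $N$ vertices remain, the strong factors among them still form a Poisson process with the original intensity. Let $\Gamma$ be the component of the first remaining vertex, with expectation $E_N$. Define $a(0)=b(0)=0$ and
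\begin{align*}
a(N)&=E_N[H_0^\Gamma(0)+a(N-|\Gamma|)],\qquad X=H_0^\Gamma(0)+a(N-|\Gamma|)-a(N),\\
b(N)&=E_N[X^2/2+\dot H_0^\Gamma(0)+b(N-|\Gamma|)].
\end{align*}
The first recursion can be written as
\[
a(N)-a(N-1)=E_NH_0^\Gamma(0)-\sum_{j\ge1}P_N(|\Gamma|>j)\bigl(a(N-j)-a(N-j-1)\bigr).
\]
The probabilities here sum to at most $1/2$, so the increments of $a$ are bounded by $C$. In the same way, using Lemma~\ref{lem:smooth}, so are those of $b$. Both $|\Gamma|$ and $\sup|H^\Gamma|$ have exponential tails. Lemma~\ref{lem:smooth} and a Taylor expansion therefore give, for small $|\lambda|$,
\[
E_N\exp\Bigl(\lambda H_0^\Gamma(\lambda)+\lambda[a(N-|\Gamma|)-a(N)]+\lambda^2[b(N-|\Gamma|)-b(N)]\Bigr)=1+O(|\lambda|^3).
\]
By induction on $N$, the first term on the right of (\ref{eq:interp}) is $a(n)+\lambda b(n)+O(n\lambda^2)$. Finally, $a(n)=E\sum_\Gamma H_0^\Gamma(0)$.
\end{proof}

\section{Proof of Proposition \ref{prop:mgf}: the lower bound}\label{sec:lower}

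It remains to find a trial with $P_n(\pi)\le EF'_n+Cn^{1-\delta_0}$. With error $o(n)$, a bound of this kind is the M\'ezard--Parisi formula, proved by Panchenko (2026a, 2026b) and OpenAI (2026). Polynomial errors for the Sherrington--Kirkpatrick model were obtained by Aronow and Lopatto (2026). We need a polynomial error in the diluted case, and give a direct proof using the scheme of Aizenman, Sims and Starr (2003). The use of added test factors follows Panchenko, and control of branching times on average by martingale increments appears in the OpenAI proof. The rate comes from showing that polynomially many tests suffice.

In this section $L\ge4$ is a power of two and $m_\ell=\ell/L$. Then $0\le\omega_{t,r}\le1/L$, so that
\begin{equation}\label{eq:weights}
0\le\omega(T)\le L^{-|I|},\qquad\text{where $I$ is the set of internal nodes of $T$.}
\end{equation}

Let $1\le j<L$. The \emph{profile} of a random spin built from levels $j+1,\ldots,L$ is the family $x=(x_T)_{T\in\cT_{j+1}}$, where $x_T\in\mathbb R^{S^{|T|}}$ is the joint law of its replicas. Let $\cX_j$ be the set of all profiles. It lies in the unit ball for the inner product
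\[
(x,y)=\sum_{T\in\cT_{j+1}}\omega(T)\,2^{-|T|}\,x_T\cdot y_T .
\]

\begin{lemma}\label{lem:tests}
There are a constant $C_0$ and sets $\cY_j\subset\cX_j$ with $|\cY_j|\le L^{C_0}$ such that every $x\in\cX_j$ is within distance $2L^{-2}$ of some $\sum_{y\in\cY_j}c_yy$ with all $|c_y|\le2$.
\end{lemma}

\begin{proof}
\emph{Step 1: mixed differences.} Fix a shape with $k$ leaves. Regard $x$ as a function of the times $(t_v)\in\{0,\ldots,L-1\}^I$, equal to zero when they are not admissible. Let $A\subset I$ contain no two adjacent nodes, and fix the times outside $A$. For each $v\in A$ take times
\[
t_{v,1}<t'_{v,1}<t_{v,2}<t'_{v,2}<\cdots .
\]
For $i=(i_v)_{v\in A}$, let $\nabla_ix$ be the mixed difference of $x$, taken between $t'_{v,i_v}$ and $t_{v,i_v}$ in each variable $v\in A$. We claim that
\begin{equation}\label{eq:mixed}
\sum_i|\nabla_ix|^2\le81^k .
\end{equation}

We may assume that the fixed times violate no constraint among themselves. Each $v\in A$ then has its own interval of admissible times, lying strictly after the time $t_v^-$ of its parent. For the root take $t_v^-=j$. Write $E_t$ for conditional expectation given the levels up to $t$. We define random vectors $Z_v$ from the leaves upward, where $v'$ runs over the children of $v$:
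\begin{itemize}
\item at a leaf, $Z_v\in\mathbb R^S$ is the point mass at the spin;
\item at an internal node $v\notin A$, let $Z_v=\bigotimes_{v'}E_{t_v}Z_{v'}$;
\item at $v\in A$, let $Z_v=\bigl(E_{t_v^-}[\Pi_{t'_{v,i}}-\Pi_{t_{v,i}}]\bigr)_i$, where $\Pi_t=\bigotimes_{v'}E_tZ_{v'}$ for admissible $t$ and $\Pi_t=0$ otherwise.
\end{itemize}
By multilinearity, the expectation of $Z_{\rm root}$ is the array $(\nabla_ix)_i$.

Let $N_v=\sup|Z_v|$ and $v\in A$. At most two of the pairs $(t_{v,i},t'_{v,i})$ have exactly one admissible member. For a pair with both members admissible, expand the tensor product to second order in the increments of the martingales $E_tZ_{v'}$. The linear term has conditional mean zero. The remainder is bounded by a sum over pairs of children. Each summand is the product of the norms of their two increments and of the $N_{v'}$ of the other children. Summing over $i$, by the Cauchy--Schwarz inequality and orthogonality of martingale increments,
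\[
N_v\le(2+r_v^2)\prod_{v'}N_{v'}\le3^{r_v}\prod_{v'}N_{v'} .
\]
The same bound is trivial for $v\notin A$. As $\sum_vr_v\le2k$, this proves (\ref{eq:mixed}).

\emph{Step 2: a subspace of polynomial dimension.} Decompose $x=\sum_\gamma D_\gamma x$ in the tensor Haar basis, for the uniform probability measure on times. Here $\gamma\in\{0,\ldots,\log_2L\}^I$. The index $\gamma_v=0$ refers to constants, and $\gamma_v\ge1$ to the Haar functions on the $2^{\gamma_v-1}$ dyadic intervals of length $2^{1-\gamma_v}L$.

On such an interval, the Haar projection equals plus or minus half the average difference between corresponding points of the two halves. Let $A$ consist of the nodes with $\gamma_v\ge1$ whose depth has a given parity. Jensen's inequality and (\ref{eq:mixed}) give $\|D_\gamma x\|_{L^2}^2\le81^k\prod_{v\in A}2^{-\gamma_v}$. Choosing the better parity and writing $\bar\gamma=\sum_v\gamma_v$,
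\[
\|D_\gamma x\|_{L^2}^2\le81^k\,2^{-\bar\gamma/2}.
\]
Discarding the terms with $\bar\gamma>G$ thus leaves a squared error of at most $C^k2^{-G/4}$. The remaining terms lie in a fixed space of dimension at most $C^k4^G$. Also, trees with more than $k_0$ leaves contribute at most $2^{-k_0}$ to $(x,x)$.

Put $\eta=L^{-2}$ and $\eta'=\eta^2/64$, and take $k_0$ and then $G$ to be large multiples of $\log L$. By (\ref{eq:weights}), there is a subspace of dimension $d\le L^{C}$ that is within $\eta'$ of every point of $\cX_j$.

\emph{Step 3: choice of the tests.} We use a volume argument of a kind familiar from reduced basis methods; see DeVore, Petrova and Wojtaszczyk (2013). Consider the Gram matrix of $r\ge2d$ elements of $\cX_j$. Its $d$ largest eigenvalues sum to at most $r$, and the others to at most $r\eta'^2$. Its determinant is therefore at most
\[
(r/d)^d(2\eta'^2)^{r-d}\le(4\eta')^r,
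\]
so the $r$ elements span a parallelepiped of volume at most $(\eta/4)^r$.

Choose a finite list $\cY_j$ for which $\operatorname{vol}(\cY_j)/\eta^{|\cY_j|}$ is at least half its supremum. The empty list has ratio one, so $|\cY_j|<2d$. Appending $x\in\cX_j$ to the list shows that $x$ is within $2\eta$ of its projection $\sum_yc_yy$ on the span. Substituting $x$ for $y$ shows that $|c_y|\le2$.
\end{proof}

Let $\varepsilon=L^{-C_0-4}$. We \emph{perturb} a system by attaching the following independent variables to each vertex $i$.
\begin{itemize}
\item For each $j$ and $y\in\cY_j$, attach a Bernoulli$(\varepsilon)$ variable $\chi_{i,y}$ at level $j+1$ and a spin $s_{i,y}$ with profile $y$. Add the term $\chi_{i,y}\log(1-\frac12\mathbf 1(s_i=s_{i,y}))$ to $H$.
\item For $y\in S$ put $\chi_{i,y}=\mathbf 1(s_i=y)$, a variable of level $L$. For each indicator $\chi_{i,y}$ of either kind, and each $\ell\ge1$ below its level, attach a field $z_{i,y,\ell}$ at level $\ell$ with density $\varrho(z)\propto(1-z^2)_+^3$. Add the term $\varepsilon z_{i,y,\ell}\chi_{i,y}$ to $H$.
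\end{itemize}
The terms containing one Bernoulli variable change the value by $O(\varepsilon)$. So the perturbation at one vertex changes it by at most $C\varepsilon L^{C_0+1}\le C/L$.

\begin{lemma}\label{lem:conc}
Let $q\in\{1,2\}$, and perturb an arbitrary system at $N\ge\varepsilon^{-6}$ vertices. Let $R_T$ be the empirical distribution of the replicas at these vertices. Then, for any values of the levels below $q$ and all $k$,
\[
\sum_{T\in\cT_q,\ |T|=k}\omega(T)\bigl\langle|R_T-\av{R_T}_q|^2\bigr\rangle_{q-1}\le C^k/L .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the fields.} Fix $\ell\ge q-1$, condition on $\cF_\ell$, and let $c\in[0,1]^N$ be deterministic. Let $B=\sum_ic_i\chi_{i,y}$, for a type $y$ that has fields at level $\ell+1$. Let $\partial$ denote the derivative in these fields in the direction $c$. Differentiating (\ref{eq:rec}) twice,
\[
\partial^2H_{\ell+1}=\varepsilon^2\sum_{t>\ell+1}m_t\bigl\langle(\av B_t-\av B_{t-1})^2\bigr\rangle_{\ell+1}\ge\frac{\varepsilon^2}L\Var_{\ell+1}B .
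\]
Given the rest of level $\ell+1$, these fields have tilted density $f\propto e^{m_{\ell+1}H_{\ell+1}}\prod_i\varrho(z_i)$. This is a $C^2$ function of compact support, so $\int\partial^2f=0$, and hence $\int f\,\partial^2\log f\le0$. Each marginal of $f$ is at most $e^{2\varepsilon}\varrho$, and $(\log\varrho)''$ is integrable against $\varrho$. Therefore $m_{\ell+1}\av{\partial^2H_{\ell+1}}_\ell\le CN$, and
\begin{equation}\label{eq:freeze}
\av{\Var_{\ell+1}B}_\ell\le CNL^2/\varepsilon^2 .
\end{equation}

\emph{Step 2: the tests.} Let $j\ge\ell+1$, and let $x_i\in\cX_j$ be the profile of $s_i$ under the tilted law given $\cF_j$. For $y\in\cY_j$, let $x_i^-$ be the same profile in the system with all terms containing $\chi_{i,y}$ removed. By Lemma~\ref{lem:tree} at level $j+1$, the tilted odds of $\chi_{i,y}=1$ given $\cF_j$ are
\[
\frac\varepsilon{1-\varepsilon}\,e^{O(\varepsilon L)}\bigl(1-m_{j+1}(x_i^-,y)\bigr).
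\]
Conditional on $\chi_{i,y}=0$, the profile of $s_i$ is $x_i^-$. So $x_i-x_i^-$ has norm $O(\varepsilon)$, and
\[
\av{\chi_{i,y}}_j=\varepsilon\bigl(1-m_{j+1}(x_i,y)+O(\varepsilon L)\bigr).
\]

Put $\xi=N^{-1}\sum_ic_i(x_i-\av{x_i}_{\ell+1})$. Since $\Var_{\ell+1}\av B_j\le\Var_{\ell+1}B$, inequality (\ref{eq:freeze}) gives
\[
\av{(\xi,y)^2}_\ell\le CL^4\bigl(\varepsilon^{-4}N^{-1}+\varepsilon^2\bigr)\le C\varepsilon^2L^4 .
\]
The vector $\xi$ is a difference of two subconvex combinations of profiles. By Lemma~\ref{lem:tests},
\[
(\xi,\xi)\le2\sup_{x\in\cX_j}|(\xi,x)|\le8L^{-2}+4\sum_{y\in\cY_j}|(\xi,y)|,
\]
and so
\begin{equation}\label{eq:label}
\av{(\xi,\xi)}_\ell\le CL^{-2}.
\end{equation}

\emph{Step 3: telescoping over the tree.} Let $X_{i,T}$ be the point mass at $s_i$ if $T$ is a leaf. If $T$ has root time $t$ and subtrees $T_1,\ldots,T_r$, let $X_{i,T}=\bigotimes_a\av{X_{i,T_a}}_t$. Then $|X_{i,T}|\le1$, and the profile $x_i$ of Step 2 has coordinates $\av{X_{i,T}}_j$.

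Fix a shape with $k$ leaves, and let $T_v$ be the subtree at $v$. Write $R_T$ as the average over $i$ of the tensor product of the $k$ point masses. Visit the nodes in a fixed order, children before parents. At $v$, replace the factor $X_{i,T_v}$ by $\av{X_{i,T_v}}_\ell$, where $\ell$ is the time of the parent. At the root, replace it by $\av{X_{i,T}}_q$.

This expresses $R_T-\av{R_T}_q$ as a sum of at most $2k$ terms. Up to the order of the tensor factors, the term of a node $v$ other than the root is
\[
\frac1N\sum_iW_i\otimes\bigl(X_{i,T_v}-\av{X_{i,T_v}}_\ell\bigr).
\]
The $W_i$ are probability vectors that do not depend on the times in $T_v$. Given the path up to time $\ell$, they are independent of the branch leading to $v$. With $X=X_{i,T_v}$ and $j=\max\{t_v-1,\ell+1\}$, split
\[
X-\av X_\ell=\bigl(X-\av X_j\bigr)+\bigl(\av X_j-\av X_{\ell+1}\bigr)+\bigl(\av X_{\ell+1}-\av X_\ell\bigr).
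\]
For the root take $\ell=q-1$ and omit the third part. We bound the mean square contributed by each part, summed over all times with the weights (\ref{eq:weights}).

The third part is an increment of a martingale bounded by one. By Jensen's inequality in $i$, and summation over the time $\ell$ of the parent, it contributes at most $1/L$.

If $v$ is a leaf, the first two parts together contribute at most $C^kL^{-2}$, by (\ref{eq:freeze}) with $y\in S$. So let $v$ be internal. Both parts vanish unless $j=t_v-1$. In that case, with $t=t_v$, the first part has mean square at most that of $X-\bigotimes_{v'}\av{X_{i,T_{v'}}}_{t-1}$. This is at most the mean of
\[
r_v\sum_{v'}\bigl|\av{X_{i,T_{v'}}}_t-\av{X_{i,T_{v'}}}_{t-1}\bigr|^2,
\]
where $v'$ runs over the children of $v$. Summing over $t$ gives a contribution of at most $r_v^2/L$.

For the second part, fix the times outside $T_v$ and condition on the $W_i$. Apply (\ref{eq:label}), taking for $c_i$ each coordinate of $W_i$ in turn, and sum over $j$. The contribution is at most $C|S|^k2^k\cdot L\cdot L^{-2}$.

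Summing over nodes and shapes proves the lemma.
\end{proof}

Now take a perturbed system on $N\ge\varepsilon^{-6}$ vertices, with its factors at level $0$, and call it the \emph{base}. Sample its levels $0$ and $1$ from the tilted law. They determine a random trial $\pi$, with exponents $0,m_2,\ldots,m_L$, as follows. The initial level of $\pi$ is a uniform vertex $i$. Its further levels are levels $2,\ldots,L$ of the base, drawn from the tilted law given $\cF_1$. Its spin is $s_i$. Thus $\pi_T=\av{R_T}_1$ for $T\in\cT_2$.

\begin{lemma}\label{lem:cavity}
Add to the base a possibly empty component $\Gamma$ on new vertices, and $D$ weak factors. Suppose that each argument of these weak factors is either a prescribed new spin or the spin at an independent uniform vertex of the base. Let $V$ be the total added to $H$. Let $\tilde V$ be obtained from $V$ by replacing every base argument by an independent copy of the spin of $\pi$. Then, for a constant $a\in(0,1/2]$,
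\[
|EV_0-E\tilde V_0|\le C(1+D)^2L^{-a},
\]
where $\tilde V_0$ is computed for the trial $\pi$ and the expectation includes $\pi$.
\end{lemma}

\begin{proof}
Each of $V_0$, $V_1$ and $\tilde V_0$ is within $CD$ of the free energy of $\Gamma$ alone. So we may assume that $D\le L$, and we have $V_0=\av{V_1}_0+O(D^2/L)$.

Condition on $\cF_1$, and place the initial levels of the copies at level $1$. Replace the base arguments by copies, one factor at a time. When all are replaced, $V_1$ has become $\tilde V_0$.

In one such step, let $\av\cdot'$ refer to the system that contains the other $D-1$ factors. By Lemma~\ref{lem:tree} at level $2$, adding the last factor, in either version, changes $H_1$ by
\[
\kappa(w)-\sum_{T\in\cT_2}\omega(T)\Bigl\langle\prod_aU_w^a\Bigr\rangle'_1+O(1/L).
\]
Averaging over a uniform vertex integrates the corresponding argument against $R_T$. Averaging over a copy integrates it against $\pi_T$. The two versions therefore differ in expectation by at most
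\begin{equation}\label{eq:step}
K\sum_{T\in\cT_2}\omega(T)\theta^{|T|}E\av{\|R_T-\pi_T\|_1}'_1+C/L .
\end{equation}

Build the primed system by adding its $D-1$ factors one at a time. Let $\av\cdot^{(r)}$ refer to the stage with $r$ factors, and put $\rho_r=\av{R_T}^{(r)}_2$. Then
\begin{equation}\label{eq:chain}
R_T-\pi_T=(R_T-\rho_{D-1})+\sum_{r=0}^{D-2}(\rho_{r+1}-\rho_r)+(\rho_0-\pi_T).
\end{equation}
Adding one weak factor $V'$ multiplies the tilted law along each branch of $T$ by $\exp\sum_\ell m_\ell(V'_\ell-V'_{\ell-1})$. Summation by parts shows that this is at most $C$. With $k=|T|$, it follows that
\[
|\rho_{r+1}-\rho_r|^2\le C^k\av{|R_T-\rho_r|^2}_2^{(r)} .
\]
The laws of level $2$ at the various stages have mutual densities at most $e^{Cm_2D}\le C$. Apply Lemma~\ref{lem:conc} to each stage with $q=2$, and to the base with $q=1$ for the last term of (\ref{eq:chain}). By the Cauchy--Schwarz inequality,
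\[
\sum_{T\in\cT_2,\ |T|=k}\omega(T)E\av{\|R_T-\pi_T\|_1}'_1\le\min\{2,(1+D)C_1^kL^{-1/2}\}\le2(1+D)C_1^{2ak}L^{-a},
\]
for a constant $C_1$ and any $a\in(0,1/2]$. Choose $a$ so that $C_1^{2a}\theta<1$. Then (\ref{eq:step}) is at most $C(1+D)L^{-a}$, and there are $D$ steps.
\end{proof}

\begin{lemma}\label{lem:lower}
For some $\delta_0\in(0,1/2]$, we have $EF'_n\ge\inf_\pi P_n(\pi)-Cn^{1-\delta_0}$.
\end{lemma}

\begin{proof}
Let $\bar n\in[2n/3,n]$ be the expected number of components of the strong factors. Define a probability measure $\mu$ on components, up to isomorphism, by $E\sum_\Gamma f(\Gamma)=\bar n\int f\,d\mu$. Size and total weight have exponential tails under $\mu$. Put $J=\inf_\pi\int\Psi_\pi\,d\mu$, so that $|J|\le C$ and $\inf_\pi P_n(\pi)=\bar nJ$.

Let $\Gamma_1,\Gamma_2,\ldots$ be independent with law $\mu$. Form the disjoint union of the first $j$ of them, with $N_j$ vertices. Add Poisson$(\alpha'N_j)$ weak factors at uniform vertices, and perturb every vertex. Let $f_j$ be the value of this system.

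We first show that
\begin{equation}\label{eq:iid}
|EF'_n-f_{\lfloor\bar n\rfloor}|\le C(n^{1-c}+n/L).
\end{equation}
The term $n/L$ accounts for the perturbation. Match the components of the two models as far as possible by unweighted isomorphism type, and give matched components the same weights and marks.

There are at most $C^r$ types of acyclic components with at most $r$ factors. For each type, the two counts have means that differ by at most one. Their variances are at most $Cn$, since one factor changes a count by at most $K$. An exploration of $r$ factors closes a cycle with probability at most $Cr^2/n$. Hence the expected number of vertices and strong factors in unmatched components is at most
\[
C^r\sqrt n+Cr^3+Cne^{-cr}.
\]
This is $O(n^{1-c})$ when $r$ is a small multiple of $\log n$. The weak factors can be coupled so that the expected number of discrepancies is at most $C$ times the number of unmatched vertices. This proves (\ref{eq:iid}).

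Now let $j\ge\varepsilon^{-6}$. Condition on the components, and write $N=N_j$, $\Gamma=\Gamma_{j+1}$ and $s=|\Gamma|$. In system $j+1$, the number of weak factors lying within the old vertices has mean
\[
\gamma=\alpha'N\bigl(N/(N+s)\bigr)^{K-1}.
\]
Take these factors, with the old components and their perturbation, as a base common to systems $j$ and $j+1$. System $j$ adds weak factors on the old vertices, with mean $(K-1)\alpha's+O(s^2/N)$. System $j+1$ adds $\Gamma$ and its perturbation, weak factors with exactly one new argument, with mean $K\alpha's+O(s^2/N)$, and weak factors with several new arguments, with mean $O(s^2/N)$.

Dropping the $O(s^2/N)$ terms and the perturbation of $\Gamma$ costs $C(s^2/N+s/L)$. Replacing $\gamma$ by $\alpha'N$ changes the law of the base by at most $Cs/\sqrt N$ in total variation, and so costs $Cs^2/\sqrt N$. The base, and with it the trial $\pi$, is now independent of $\Gamma$. Applying Lemma~\ref{lem:cavity} to each of the two additions,
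\[
f_{j+1}-f_j\ge E\Psi_\pi(\Gamma)-CL^{-a}\ge J-CL^{-a}.
\]

Sum over $j$, using $|f_j|\le Cj$ for the first term. By (\ref{eq:iid}),
\[
EF'_n\ge\bar nJ-C\bigl(nL^{-a}+\varepsilon^{-6}+n^{1-c}\bigr).
\]
For large $n$, take $L$ to be the largest power of two with $\varepsilon^{-6}=L^{6C_0+24}\le\sqrt n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mgf}]
By Lemma~\ref{lem:lower} there is a trial with $P_n(\pi)\le EF'_n+Cn^{1-\delta_0}$. Apply Lemma~\ref{lem:upper} to it.
\end{proof}

\section*{References}
\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Abbe, E. and Montanari, A. (2015). Conditional random fields, planted constraint satisfaction, and entropy concentration. \emph{Theory Comput.} \textbf{11}.
\item Aizenman, M., Sims, R. and Starr, S. L. (2003). Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B} \textbf{68} 214403.
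\item Aronow, P. M. and Lopatto, P. (2026). Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model. arXiv:2609.09103.
\item Barbour, A. D., Karo\'nski, M. and Ruci\'nski, A. (1989). A central limit theorem for decomposable random variables with applications to random graphs. \emph{J. Combin. Theory Ser. B} \textbf{47} 125--145.
\item Cao, S. (2021). Central limit theorems for combinatorial optimization problems on sparse Erd\H{o}s--R\'enyi graphs. \emph{Ann. Appl. Probab.} \textbf{31}.
\item Chatterjee, A., Coja-Oghlan, A., M\"uller, N., Riddlesden, C., Rolvien, M., Zakharov, P. and Zhu, H. (2024). The number of random 2-SAT solutions is asymptotically log-normal. In \emph{Proc. APPROX/RANDOM 2024}.
\item Chatterjee, S. (2008). A new method of normal approximation. \emph{Ann. Probab.} \textbf{36} 1584--1610.
\item Chen, L. H. Y., Goldstein, L. and Shao, Q.-M. (2011). \emph{Normal Approximation by Stein's Method}. Springer.
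\item Chen, W.-K. (2023). A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. arXiv:2311.08351.
\item Chen, W.-K., Dey, P. and Panchenko, D. (2017). Fluctuations of the free energy in the mixed $p$-spin models with external field. \emph{Probab. Theory Related Fields} \textbf{168} 41--53.
\item Coja-Oghlan, A., Kaaser, D., Rolvien, M., Zakharov, P. and Zampetakis, K. (2026). Fluctuations of the Ising free energy on Erd\H{o}s--R\'enyi graphs. arXiv:2601.08590.
\item DeVore, R., Petrova, G. and Wojtaszczyk, P. (2013). Greedy algorithms for reduced bases in Banach spaces. \emph{Constr. Approx.} \textbf{37} 455--466.
\item Eldan, R. and Lee, J. R. (2018). Regularization under diffusion and anticoncentration of the information content. \emph{Duke Math. J.} \textbf{167} 969--993.
\item Franz, S. and Leone, M. (2003). Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.} \textbf{111} 535--564.
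\item Glasgow, M., Kwan, M., Sah, A. and Sawhney, M. (2024). A central limit theorem for the matching number of a sparse random graph. arXiv:2402.05851.
\item Goldstein, L. (2013). A Berry--Esseen bound with applications to vertex degree counts in the Erd\H{o}s--R\'enyi random graph. \emph{Ann. Appl. Probab.} \textbf{23} 617--636.
\item Guerra, F. and Toninelli, F. L. (2004). The high temperature region of the Viana--Bray diluted spin glass model. \emph{J. Stat. Phys.} \textbf{115} 531--555.
\item OpenAI (2026). The M\'ezard--Parisi formula for diluted spin glasses. Preprint, github.com/openai/math.
\item Panchenko, D. (2026a). The M\'ezard--Parisi formula. arXiv:2610.39545.
\item Panchenko, D. (2026b). The M\'ezard--Parisi formula for diluted Potts models. arXiv:2611.20345.
\item Panchenko, D. and Talagrand, M. (2004). Bounds for diluted mean-fields spin glass models. \emph{Probab. Theory Related Fields} \textbf{130} 319--336.
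\item Paouris, G. and Valettas, P. (2018). A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} \textbf{46} 1441--1454.
\item Talagrand, M. (2007). Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis. \emph{J. Stat. Phys.} \textbf{126} 837--894.
\item Viana, L. and Bray, A. J. (1985). Phase diagrams for dilute spin glasses. \emph{J. Phys. C} \textbf{18} 3037--3051.
\end{list}

\end{document}
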